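\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tS}{\widetilde{S}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Zeros of odd order of degree $4$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
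\begin{abstract}
We prove that the complete $L$-function of every cuspidal automorphic
representation of $\GL_4(\A_\Q)$ vanishes to odd order at infinitely many
points. Nothing is assumed about the conductor or toward the Ramanujan
conjecture. The result applies, for example, to the symmetric cube and
Rankin--Selberg $L$-functions of modular forms.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{hardy}, Hardy proved that $\zeta(s)$ has infinitely many zeros
on the critical line. His method detects changes of sign, so the zeros
that it finds have odd order. One expects all but finitely many zeros of
any complete cuspidal $L$-function to be simple, and the following is a
very weak form of that expectation.
\begin{conjecture}\label{conj:odd}
For every $d\ge1$ and every unitary cuspidal automorphic representation
$\pi$ of $\GL_d(\A_\Q)$, the order of the complete $L$-function
$\Lambda(s,\pi)$ is odd at infinitely many points.
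\end{conjecture}
Equivalently, $\Lambda(s,\pi)$ is not a rational function times the
square of an entire function. For $d\le2$ this is true, and often much
more is known. For instance, Hafner \cite{hafner} obtained a positive
proportion of critical zeros for holomorphic eigenforms of level $1$,
and the $L$-function of a holomorphic newform has infinitely many simple
zeros, by work of Conrey--Ghosh \cite{cg} and Booker \cite{b16}.

The case $d=3$ is due to Booker \cite{b15}. He observed that if the
conjecture fails then $L(s,\pi)^{1/2}$ behaves like an $L$-function of
degree $d/2$, and he extended to such functions the theorem of
Kaczorowski and Perelli \cite{kp53} that the degrees in $(1,\frac53)$ do
not occur. For the Selberg class this gap is now known to be all of
$(1,2)$ \cite{kp2}, and a corresponding extension of Booker's result was
announced by Oliver \cite{oliver}. However, no gap theorem can reach
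$d=4$, since $L$-functions of degree $2$ exist. Nor is there a
classification to appeal to in the literature. Even for Euler products
and functional equations of exactly the shape of those of a holomorphic
newform, the recent theorem of Booker, Lee and Zubrilina \cite{blz} gives
for general level only the finiteness of the set of solutions of a given
growth. The square root of a degree $4$ $L$-function is far from that
shape. In general its Euler factors are not reciprocal polynomials and its
character twists are multivalued, and its conductor is $\sqrt{N}$, where $N$
is the conductor of $\pi$, so it is usually irrational.

In this paper, we prove the conjecture for $d=4$. We show that if it
fails for $\pi$ then a positive proportion of the character twists of
$\Lambda(s,\pi)$ are exact squares, and that this is incompatible with the
large sieve. The passage to twists uses the maps $\alpha\mapsto\alpha+1$
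and $\alpha\mapsto-1/(\sqrt{N}\alpha)$, which act on the additive twists
of $L(s,\pi)^{1/2}$. When $N$ is not a square, the second map takes
rational points to irrational ones, about which automorphy tells us
little. We return to a rational point by means of a solution of Pell's
equation.

\subsection{Main results}
\begin{theorem}\label{thm:gl4}
Conjecture~\ref{conj:odd} is true for $d=4$.
\end{theorem}
This is the case $k=2$, $r=1$ of the following result. Note that the
hypothesis on the conductor is vacuous for $k=2$.
\begin{theorem}\label{thm:main}
Let $k\ge2$ and $1\le r<k^2$ be integers. For $i=1,\ldots,r$, let $\pi_i$
be a unitary cuspidal automorphic representation of $\GL_{d_i}(\A_\Q)$,
where $d_1+\cdots+d_r=2k$ and the $\pi_i$ are pairwise non-isomorphic.
Let $N$ be the product of their conductors, and suppose that $N^2$ is the
$k$th power of an integer. Then $\prod_{i=1}^r\Lambda(s,\pi_i)$ has
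infinitely many zeros whose order is not divisible by $k$.
\end{theorem}

\subsection{Applications}
By the functional equation, infinitely many of these zeros satisfy
$\Re(s)\ge\frac12$. The local factors have neither zeros nor poles there,
so we may omit any finite number of them. In the first corollary we take
all Euler products over the unramified primes.
\begin{corollary}
Each of the following functions has infinitely many zeros of odd order
with $\Re(s)\ge\frac12$:
\begin{itemize}
\item[(i)] $L(s,\Sym^3\pi)$, where $\pi$ is a unitary cuspidal
representation of $\GL_2(\A_\Q)$ that is neither dihedral nor tetrahedral;
\item[(ii)] $L(s,\pi\times\pi')$, where $\pi$ and $\pi'$ are non-dihedral
unitary cuspidal representations of $\GL_2(\A_\Q)$ that are not twists of
each other;
\item[(iii)] $L(s,\Pi)$, where $\Pi$ is a unitary cuspidal representation
of $\GL_2$ over a quadratic field.
\end{itemize}
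\end{corollary}
\begin{proof}
The functions in (i) and (ii) are attached to cuspidal representations of
$\GL_4(\A_\Q)$, by Kim--Shahidi \cite{ks} and Ramakrishnan \cite{ram},
respectively. In (iii), by \cite[Chapter~3]{ac}, the automorphic induction
of $\Pi$ is either cuspidal or the isobaric sum of two non-isomorphic
cuspidal representations of $\GL_2(\A_\Q)$. Thus Theorem~\ref{thm:main}
applies in each case.
\end{proof}
For example, (i) includes the symmetric cube of any elliptic curve over
$\Q$ without complex multiplication. Taking $k=r=2$ in
Theorem~\ref{thm:main}, we can also compare the zeros of two
$L$-functions.
\begin{corollary}
Let $\pi_1$ and $\pi_2$ be non-isomorphic unitary cuspidal representations
of $\GL_{d_1}(\A_\Q)$ and $\GL_{d_2}(\A_\Q)$, with $d_1+d_2=4$. Then
there are infinitely many $\rho\in\C$ such that
$$
\ord_{s=\rho}\Lambda(s,\pi_1)\not\equiv
\ord_{s=\rho}\Lambda(s,\pi_2)\pmod2.
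$$
\end{corollary}

\subsection{Concluding remarks}
\begin{remarks}\hspace{1mm}
\begin{enumerate}
\item
The proof does not place the zeros on the critical line, and it gives no
lower bound for their counting function. It says nothing about
Conjecture~\ref{conj:odd} for $d\ge5$, since it is only in degree $2$ that
the functional equation exchanges additive twists with additive twists.
\item
Several of our steps have precedents. The extraction of a root, and the
treatment of its $\Gamma$-factor through Stirling's expansion, are from
\cite{b15}. For single-valued functions of degree $2$, sharper forms of
Proposition~\ref{prop:recip} appear in the work of Booker \cite{b03} and
Kaczorowski--Perelli \cite{kp15}, and the former uses such a formula to
transfer holomorphy from an $L$-function to its twists. Kaczorowski,
Perelli and Radziejewski \cite{kpr} compose these transformations along
continued fractions to restrict the possible conductors in degree $2$.
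The use of a family of twisted functional equations to estimate
coefficients goes back to Duke and Iwaniec \cite{di}. What we add is the
separation of the multivalued terms by a field trace, the use of Pell's
equation, and the comparison with Rankin--Selberg theory that takes the
place of a converse theorem.
\end{enumerate}
\end{remarks}

\section{Basic properties}
Throughout this section, $k\ge2$ and
$\pi=\pi_1\boxplus\cdots\boxplus\pi_r$ is an isobaric sum of pairwise
non-isomorphic unitary cuspidal representations, of total degree $2k$ and
conductor $N$. We write $\tilde\pi$ for its contragredient,
$e(z)=e^{2\pi iz}$, and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. Implied
constants may depend on the representation $\pi$. We use the following
standard facts.
\begin{itemize}
\item[(P1)] (\cite{gj,js81}; see also \cite[\S2]{rs}.) We have
$\Lambda(s,\pi)=\gamma(s,\pi)L(s,\pi)$, where
$$
\gamma(s,\pi)=\prod_{j=1}^{2k}\Gamma_\R(s+\mu_j),\quad
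L(s,\pi)=\prod_pP_p(p^{-s})^{-1},\quad
P_p(X)=\prod_{j=1}^{2k}(1-\alpha_{p,j}X),
$$
with $\Re(\mu_j)>-\frac12$ and $|\alpha_{p,j}|<\sqrt{p}$. The product
converges absolutely for $\Re(s)>1$, and the parameters of $\tilde\pi$ are
the complex conjugates of those of $\pi$. The function $\Lambda(s,\pi)$ is
meromorphic with finitely many poles, and is entire unless some $\pi_i$ is
a character of the form $|\cdot|^{it}$. Moreover, $L(s,\pi)$ has at most
polynomial growth in vertical strips, and for some $\epsilon$ of modulus $1$,
$$
\Lambda(s,\pi)=\epsilon N^{\frac12-s}\Lambda(1-s,\tilde\pi)
=\epsilon N^{\frac12-s}\overline{\Lambda(1-\bar{s},\pi)}.
$$
\item[(P2)] (\cite{js81}.) Put $a(p^m)=\sum_j\alpha_{p,j}^m$. The partial
Rankin--Selberg $L$-function of $\pi\times\tilde\pi$ has a pole of order at
most $r$ at $s=1$, so that
$$
\sum_p\sum_{m=1}^\infty\frac{|a(p^m)|^2}{mp^{m\sigma}}
\le r\log\frac1{\sigma-1}+O(1)\quad\text{for }1<\sigma\le2.
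$$
\item[(P3)] (\cite{js81}.) An isobaric sum is determined by all but
finitely many of its Euler factors.
\item[(P4)] (\cite{js85}.) For each prime $p$ there is an $e_p\ge1$ such
that, for any character $\omega$ of $\Q_p^\times$ of conductor $p^e$ with
$e\ge e_p$, the twist $\pi_p\otimes\omega$ has $L$-factor $1$ and conductor
$p^{2ke}$. For $p\nmid N$ one may take $e_p=1$.
\end{itemize}
For a primitive Dirichlet character $\chi$, we normalize $\pi\otimes\chi$
so that $P_p(X)$ is replaced by $P_p(\chi(p)X)$ whenever $\chi(p)\ne0$.

If $\eta$ is a primitive character with $\pi\otimes\eta\cong\pi$, then
$\eta^{2k}=1$ by comparison of central characters, and $\eta$ is
unramified outside $N$ by (P4). Thus there are finitely many such $\eta$.
We fix
$$
M=(2N)^\ell,
$$
with $\ell\ge2$ so large that their conductors all divide $(2N)^{\ell-1}$
and $\ell\ge e_p$ for every $p\mid N$. We say that a primitive character
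$\chi$ is \emph{exceptional} if its conductor is divisible by $M$ and
$\Lambda(s,\pi\otimes\chi)$ is the $k$th power of an entire function.

Let $b(n)$ be the multiplicative function defined by
$$
E_p(X)=\sum_{m=0}^\infty b(p^m)X^m
=\exp\biggl(\sum_{m=1}^\infty\frac{a(p^m)}{km}X^m\biggr),
$$
so that $E_p(X)^k=P_p(X)^{-1}$. For $\alpha\in\R$ we set
$$
G(s,\alpha)=\sum_{n=1}^\infty\frac{b(n)e(n\alpha)}{n^s}
\quad\text{and}\quad
\tG(s,\alpha)=\sum_{n=1}^\infty\frac{\overline{b(n)}e(n\alpha)}{n^s}.
$$
These series converge absolutely for $\Re(s)>1$, by
Lemma~\ref{lem:meansquare} below, and have period $1$ in $\alpha$. We omit
$\alpha$ when it is $0$; thus $G(s)^k=L(s,\pi)$ and
$\tG(s)^k=L(s,\tilde\pi)$. The role of the conductor of $G(s)$ is played by
$$
q=N^{1/k}.
$$
For functions $F_1,F_2$ holomorphic on $\Re(s)>1$, we write
$F_1\equiv F_2$ if $F_1-F_2$ continues holomorphically to $\Re(s)>0$.
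Finally, $\varphi^*(m)$ denotes the number of primitive characters
modulo $m$.

Our goal in this section is to prove the following three propositions. The
first gives relations between additive twists, the second turns such
relations into exceptional characters, and the third limits how many
exceptional characters there can be.

\begin{proposition}[Reciprocity]\label{prop:recip}
Suppose that $\sum_j\mu_j\in\R$, and that all but finitely many zeros of
$\Lambda(s,\pi)$ have order divisible by $k$. Then for each
$\alpha\in\R^\times$ there is a constant $C\in\C^\times$ such that
$$
G(s,\alpha)\equiv C(q\alpha^2)^s\,\tG\Bigl(s,-\frac1{q\alpha}\Bigr).
$$
The same holds with $G$ and $\tG$ interchanged.
\end{proposition}

\begin{proposition}[Existence of exceptional characters]\label{prop:exist}
Let $c$ be a positive multiple of $M$, and let $c_2$ be its largest divisor
coprime to $M$. Suppose that
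$$
G(s,1/c)\equiv C\lambda^s\tG(s,1/c')
$$
for some $C\in\C$, $c'\in\Z_{>0}$ and $\lambda>0$, where $\lambda n\notin\Z$
for every positive integer $n$ coprime to $c$. Then there are at least
$\varphi^*(c_2)$ exceptional characters of conductor $c$.
\end{proposition}

\begin{proposition}[Scarcity of exceptional characters]\label{prop:scarce}
Let $\NN(R)$ be the number of exceptional characters with conductor in
$(R,2R]$. Then
$$
\int_1^\infty\frac{\NN(R)}{R^{3+2\varepsilon}}\,dR
\ll\varepsilon^{-r/k^2}\quad\text{for }0<\varepsilon\le1.
$$
\end{proposition}

\subsection{Lemmas}
\begin{lemma}\label{lem:meansquare}
For $1<\sigma\le2$ we have
$\sum_{n=1}^\infty|b(n)|^2n^{-\sigma}\ll(\sigma-1)^{-r/k^2}$. In particular,
$\sum_{n=1}^\infty|b(n)|n^{-\sigma}$ converges for every $\sigma>1$.
\end{lemma}
\begin{proof}
The first Lebedev--Milin inequality \cite[\S5.1]{duren} states that if
$\exp\bigl(\sum_{m\ge1}u_mX^m\bigr)=\sum_{m\ge0}v_mX^m$ then
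$\sum_{m\ge0}|v_m|^2\le\exp\bigl(\sum_{m\ge1}m|u_m|^2\bigr)$. Applied to
$E_p(p^{-\sigma/2}X)$, it gives
$$
\sum_{m=0}^\infty\frac{|b(p^m)|^2}{p^{m\sigma}}
\le\exp\biggl(\frac1{k^2}\sum_{m=1}^\infty
\frac{|a(p^m)|^2}{mp^{m\sigma}}\biggr).
$$
We take the product over $p$ and use (P2). The second assertion follows
from the Cauchy--Schwarz inequality.
\end{proof}

Let $\MM$ be the field of meromorphic functions on $\Re(s)>0$. By
restriction we regard it as a subfield of the field of meromorphic
functions on $\Re(s)>1$, and we call an element $F$ of the larger field a
\emph{radical} if $F^k\in\MM$.
\begin{lemma}\label{lem:trace}
Let $F_1,\ldots,F_J$ be radicals whose sum lies in $\MM$. Then the sum of
those $F_j$ that do not lie in $\MM$ is zero.
\end{lemma}
\begin{proof}
The field $K=\MM(F_1,\ldots,F_J)$ is a finite extension of $\MM$, and the
map $[K:\MM]^{-1}\Tr_{K/\MM}$ is the identity on $\MM$. Since $\MM$
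contains the $k$th roots of unity, $\MM(F_j)/\MM$ is Galois, and the
conjugates of $F_j$ are the elements $\zeta F_j$, with $\zeta$ running
through a group of $k$th roots of unity. If $F_j\notin\MM$ then this
group is non-trivial, so $F_j$ has trace $0$. Applying the above map to
$\sum_jF_j$, we get $\sum_jF_j=\sum_{F_j\in\MM}F_j$.
\end{proof}

For a character $\chi$ modulo $c$, not necessarily primitive, put
$$
G_\chi(s)=\sum_{n=1}^\infty\frac{b(n)\chi(n)}{n^s},\qquad
\tau(\chi,d)=\sum_{x\bmod c}\chi(x)e(dx/c),\qquad
\tau(\chi)=\tau(\chi,1).
$$
Then $G_\chi(s)^k$ is the $L$-function of a twist of $\pi$ with the Euler
factors at $p\mid c$ removed, so $G_\chi$ is a radical. If $\chi$ is
primitive and $M\mid c$, then (P4) shows that
\begin{equation}\label{eq:stable}
L(s,\pi\otimes\chi)=G_\chi(s)^k
\quad\text{and}\quad\pi\otimes\chi\text{ has conductor }c^{2k}.
\end{equation}
In that case $\Lambda(s,\pi\otimes\chi)$ is entire, since its Euler factor
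at $2$ is trivial and so no constituent can be of the form $|\cdot|^{it}$.

\begin{lemma}\label{lem:expand}
For every $c\in\Z_{>0}$ there is a finite expansion
$$
G(s,1/c)=\sum_{\chi\bmod c}\sum_jD_{\chi,j}(s)G_\chi(s),
$$
in which each $D_{\chi,j}$ is a radical, given for $\Re(s)>1$ by an
absolutely convergent Dirichlet series supported on the divisors of powers
of $c$. For primitive $\chi$ there is just one $D_{\chi,j}$, namely the
constant $\tau(\bar\chi)/\varphi(c)$. There is an analogous expansion
of $\tG(s,1/c)$.
\end{lemma}
\begin{proof}
Write $n=dn'$ with $d\mid c^\infty$ and $(n',c)=1$. Since
$e(dn'/c)=\varphi(c)^{-1}\sum_\chi\tau(\bar\chi,d)\chi(n')$, we have
$$
G(s,1/c)=\sum_{\chi\bmod c}D_\chi(s)G_\chi(s),
\quad\text{where}\quad
D_\chi(s)=\frac1{\varphi(c)}\sum_{d\mid c^\infty}
\frac{b(d)\tau(\bar\chi,d)}{d^s}.
$$
If $\chi$ is primitive then $\tau(\bar\chi,d)=\chi(d)\tau(\bar\chi)$, and
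only $d=1$ contributes.

In general, write $d=\prod_{p\mid c}p^{m_p}$. Then $\tau(\bar\chi,d)$
depends only on the residues $p^{m_p}\bmod c$, each of which is an
eventually periodic function of $m_p$. Hence $\tau(\bar\chi,d)$ is a finite
linear combination of products $\prod_{p\mid c}\phi_p(m_p)$, in which each
$\phi_p$ is either the indicator function of a point or of the form
$m\mapsto\zeta^m$ for a root of unity $\zeta$. Accordingly, $D_\chi(s)$ is
a finite linear combination of products over $p\mid c$ of factors $p^{-ms}$
or $E_p(\zeta p^{-s})$. These products are radicals, since
$E_p(\zeta p^{-s})^k=P_p(\zeta p^{-s})^{-1}$. For the last assertion,
replace $\pi$ by $\tilde\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:recip}}
The hypotheses hold for $\tilde\pi$ as well as $\pi$, so it suffices to
prove the displayed formula. Implied constants in this proof may depend on
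$\alpha$ and on an arbitrary $\varepsilon>0$. Put
$$
g(s)=(2\pi)^{-s}\Gamma(s)=\tfrac12\Gamma_\R(s)\Gamma_\R(s+1),
$$
and for $\Im(z)>0$ let $S(z)=\sum_nb(n)e(nz)$ and
$\tS(z)=\sum_n\overline{b(n)}e(nz)$. Mellin inversion gives
\begin{equation}\label{eq:mellin}
S(z)=\frac1{2\pi i}\int_{\Re(s)=2}g(s)G(s)(-iz)^{-s}\,ds.
\end{equation}
We take $z=\alpha+iy$ with $0<y\le1$, and let $\pm$ denote the sign of
$-\alpha$. Then
\begin{equation}\label{eq:size}
|(-iz)^{-s}|=|z|^{-\Re(s)}e^{\Im(s)\arg(-iz)},
\quad\text{with}\quad|z|\asymp1\quad\text{and}\quad
0<\pm\arg(-iz)<\frac\pi2.
\end{equation}

The poles of $\gamma(s,\pi)$ lie on finitely many horizontal lines. Hence
there is a $T\ge2$ such that, in the half-plane $\pm\Im(s)>T-1$, the function
$L(s,\pi)$ is holomorphic and all of its zeros have order divisible by $k$.
As this half-plane is simply connected, $G(s)$ continues holomorphically to
it, and it has polynomial growth in vertical strips because
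$|G(s)|^k=|L(s,\pi)|$. Let $\mathcal{C}_\sigma$ be the half-line
$\Re(s)=\sigma$, $\pm\Im(s)\ge T$, oriented upward. By \eqref{eq:size} and
the exponential decay of $g$, the part of \eqref{eq:mellin} outside
$\mathcal{C}_2$ is $O(1)$, uniformly in $y$. We move $\mathcal{C}_2$ to
$\mathcal{C}_{-1/4}$. The connecting segment also contributes $O(1)$, so
\begin{equation}\label{eq:halfline}
S(z)=\frac1{2\pi i}\int_{\mathcal{C}_{-1/4}}g(s)G(s)(-iz)^{-s}\,ds+O(1).
\end{equation}

On $\mathcal{C}_{-1/4}$, the function $\tG(1-s)$ is bounded and does not
vanish, so we may define a continuous function $Y$ there by
$$
g(s)G(s)=Y(s)q^{-s}g(1-s)\tG(1-s).
$$
By the functional equation,
$$
Y(s)^k=\epsilon\sqrt{N}\,\frac{\gamma(1-s,\tilde\pi)}{g(1-s)^k}
\cdot\frac{g(s)^k}{\gamma(s,\pi)}.
$$
Put $\nu=\frac12\bigl(\sum_j\mu_j-k\bigr)$. Stirling's formula gives
constants $B_0\ne0$ and $B_1$ such that
$$
\frac{\gamma(s,\pi)}{g(s)^k}
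=B_0s^\nu\Bigl(1+\frac{B_1}s+O(|s|^{-2})\Bigr)
\quad\text{as }|s|\to\infty\text{ with }|\arg{s}|\le\frac{3\pi}4.
$$
Since $\nu$ is real, the corresponding formula for $\tilde\pi$ has the same
exponent. We also have
$(1-s)^\nu s^{-\nu}=e^{\mp\pi i\nu}(1-1/s)^\nu$ on $\mathcal{C}_{-1/4}$.
Thus $Y(s)^k$ has an expansion in powers of $1/s$, to second order, with
non-zero constant term. By continuity, so does $Y(s)$; that is,
$$
Y(s)=\kappa\Bigl(1+\frac{\kappa'}s\Bigr)+O(|s|^{-2})
\quad\text{on }\mathcal{C}_{-1/4},
$$
for some $\kappa\in\C^\times$ and $\kappa'\in\C$.

We insert this in \eqref{eq:halfline}. As
$g(1-s)(-iz)^{-s}\ll|s|^{3/4}$ on $\mathcal{C}_{-1/4}$, the error term
contributes $O(1)$. In the main term we extend the integral to the whole
line $\Re(s)=-\frac14$, which by \eqref{eq:size} again costs $O(1)$. Now put
$w=-1/(qz)$, so that $(-iqz)^{-s}=(-iw)^s$, and replace $s$ by $1-s$. Using
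$g(s)/(s-1)=g(s-1)/(2\pi)$, we obtain
\begin{equation}\label{eq:modular}
\begin{aligned}
S(z)&=\frac{\kappa}{2\pi i}\int_{\Re(s)=\frac54}
\Bigl(1-\frac{\kappa'}{s-1}\Bigr)g(s)\tG(s)(-iw)^{1-s}\,ds+O(1)\\
&=-i\kappa w\tS(w)-\frac{\kappa\kappa'}{2\pi}
\sum_{n=1}^\infty\frac{\overline{b(n)}}ne(nw)+O(1).
\end{aligned}
\end{equation}

Let $w_0=-1/(q\alpha)+iy/(q\alpha^2)$. Then $w=w_0+O(y^2)$, and every point
$w'$ of the segment from $w$ to $w_0$ has $\Im(w')\gg y$. For such $w'$,
Lemma~\ref{lem:meansquare} yields
$$
\sum_{n=1}^\infty n^j|b(n)e(nw')|\ll y^{-1-j-\varepsilon}
\quad\text{for }j\in\{-1,0,1\}.
$$
The case $j=-1$ shows that the last sum in \eqref{eq:modular} is
$O(y^{-\varepsilon})$. With errors of the same size, the case $j=0$ allows
us to replace the factor $w$ by $-1/(q\alpha)$, and the case $j=1$ allows us
to replace $\tS(w)$ by $\tS(w_0)$. Hence, with $C=i\kappa/(q\alpha)$, the
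function
$$
\Delta(y)=S(\alpha+iy)
-C\tS\Bigl(-\frac1{q\alpha}+\frac{iy}{q\alpha^2}\Bigr)
$$
is $O(y^{-\varepsilon})$ for $0<y\le1$. It decays exponentially as
$y\to\infty$, so $\int_0^\infty\Delta(y)y^{s-1}\,dy$ is holomorphic for
$\Re(s)>0$. For $\Re(s)>1$ this integral equals
$$
g(s)\Bigl[G(s,\alpha)-C(q\alpha^2)^s\,
\tG\Bigl(s,-\frac1{q\alpha}\Bigr)\Bigr],
$$
and the proposition follows since $1/g(s)$ is entire.

\subsection{Proof of Proposition~\ref{prop:exist}}
We expand $G(s,1/c)$ and $\tG(s,1/c')$ by Lemma~\ref{lem:expand}. Let
$A(s)$ and $B(s)$ be the sums of those terms of the respective expansions
that do not lie in $\MM$. Lemma~\ref{lem:trace} converts the hypothesis
into an exact identity,
$$
A(s)=C\lambda^sB(s)\quad\text{for }\Re(s)>1.
$$
Here $A$ and $B$ are absolutely convergent ordinary Dirichlet series, so
the right-hand side is a series in the functions $(m/\lambda)^{-s}$ with
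$m\in\Z_{>0}$. By assumption, $m/\lambda$ is never an integer coprime to
$c$. The uniqueness theorem for general Dirichlet series therefore shows
that the coefficient of $n^{-s}$ in $A(s)$ vanishes whenever $(n,c)=1$.
Only the constant terms of the $D_{\chi,j}$ contribute to that coefficient,
so
\begin{equation}\label{eq:vanish}
b(n)\sum_{\chi\bmod c}\xi_\chi\chi(n)=0\quad\text{for all }n,
\end{equation}
for certain constants $\xi_\chi$. If $\chi$ is primitive and
$G_\chi\notin\MM$ then $\xi_\chi=\tau(\bar\chi)/\varphi(c)$.

To make use of \eqref{eq:vanish}, we must allow for the vanishing of
$b(n)$. Let $U$ be the set of $x\in(\Z/c\Z)^\times$ with the following
property: for every $Q\in\Z_{>0}$ there is an $n\equiv x\pmod{c}$ with
$(n,Q)=1$ and $b(n)\ne0$. Then $1\in U$, and $U$ is closed under products
because $b$ is multiplicative, so $U$ is a subgroup. Let $H$ be the group of
characters modulo $c$ that are trivial on $U$. By \eqref{eq:vanish}, the
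function $\sum_\chi\xi_\chi\chi$ vanishes on $U$. Since distinct characters
of $U$ are linearly independent, it follows that
\begin{equation}\label{eq:coset}
\sum_{\eta\in H}\xi_{\chi\eta}=0\quad\text{for every }\chi\bmod c.
\end{equation}

There are only finitely many classes outside $U$. Hence, for all but
finitely many primes $p$, every power $p^m$ with $b(p^m)\ne0$ lies in $U$.
For these $p$ and any $\eta\in H$ we have $E_p(\eta(p)X)=E_p(X)$, and so
$P_p(\eta(p)X)=P_p(X)$. By (P3), $\pi$ is isomorphic to its twist by the
primitive character inducing $\eta$, so the conductor of $\eta$ divides
$M/(2N)$. It follows that if $\chi$ is primitive modulo $c$ then so is
$\chi\eta$, and $G_{\chi\eta}=G_\chi$ by \eqref{eq:stable}. Thus
\eqref{eq:coset} implies that, for primitive $\chi$,
\begin{equation}\label{eq:criterion}
\sum_{\eta\in H}\tau(\overline{\chi\eta})\ne0
\quad\Longrightarrow\quad G_\chi\in\MM.
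\end{equation}

Any primitive $\chi$ modulo $c$ with $G_\chi\in\MM$ is exceptional. Indeed,
by \eqref{eq:stable}, every zero of $L(s,\pi\otimes\chi)$ with $\Re(s)>0$
then has order divisible by $k$. By (P1), the same is true of the zeros of
$\Lambda(s,\pi\otimes\chi)$ with $\Re(s)\ge\frac12$, and hence, by the
functional equation, of all of its zeros. An entire function with this
property has an entire $k$th root.

It remains to count the characters to which \eqref{eq:criterion} applies.
Write $c=c_1c_2$, and regard $H$ as a group of characters modulo $c_1$. For
$\chi_1$ modulo $c_1$, put $t(\chi_1)=\bar\chi_1(c_2)\tau(\bar\chi_1)$. By
orthogonality,
$$
\sum_{\chi_1\bmod c_1}t(\chi_1)=\varphi(c_1)e(\bar{c}_2/c_1)\ne0,
$$
where $c_2\bar{c}_2\equiv1\pmod{c_1}$. We may therefore choose $\chi_1$ with
$\sum_{\eta\in H}t(\chi_1\eta)\ne0$, and after multiplying it by an element
of $H$ we may suppose that $t(\chi_1)\ne0$. Every prime factor of $c_1$
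divides it at least twice, so the Gauss sums of the imprimitive characters
modulo $c_1$ vanish \cite[Lemma~3.1]{ik}. Hence $\chi_1$ is primitive. For
each of the $\varphi^*(c_2)$ primitive characters $\chi_2$ modulo $c_2$,
the product $\chi=\chi_1\chi_2$ is primitive modulo $c$, and
$$
\sum_{\eta\in H}\tau(\overline{\chi\eta})
=\bar\chi_2(c_1)\tau(\bar\chi_2)\sum_{\eta\in H}t(\chi_1\eta)\ne0.
$$
This completes the proof.

\subsection{Proof of Proposition~\ref{prop:scarce}}
It suffices to treat the exceptional characters of each parity separately,
so we may assume that $\gamma(s)=\gamma(s,\pi\otimes\chi)$ does not depend
on $\chi$. By (P1), there is a $\theta>0$ such that $\gamma(s)$ is
holomorphic and non-zero for $\Re(s)\ge\frac12-\theta$. We fix a
holomorphic $k$th root in that region and set
$$
V(x)=\frac1{2\pi i}\int_{\Re(s)=2}\gamma(s)^{1/k}x^{\frac12-s}\,ds
\quad\text{for }x>0.
$$
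Moving the contour to $\Re(s)=\frac12-\theta$ or to $\Re(s)=\frac52$, we see
that $V(x)\ll\min(x^\theta,x^{-2})$. For any sequence $h:\Z_{>0}\to\C$ with
$h(1)=1$ and $|h(n)|\le1$, define
\begin{equation}\label{eq:theta}
\Theta_h(x)=\sum_{n=1}^\infty\frac{b(n)h(n)}{\sqrt{n}}V(nx)
=\frac1{2\pi i}\int_{\Re(s)=2}\gamma(s)^{1/k}
\sum_{n=1}^\infty\frac{b(n)h(n)}{n^s}\,x^{\frac12-s}\,ds.
\end{equation}

We claim that there is an $X>1$, independent of $h$, such that
\begin{equation}\label{eq:lower}
\int_{1/X}^X|\Theta_h(x)|^2\,\frac{dx}x>\frac1X.
\end{equation}
Indeed, the sequences $h$ form a compact space in the product topology. The
series in \eqref{eq:theta} converges uniformly in $h$ and in $x\ge1/X$, so
the set of $h$ satisfying \eqref{eq:lower} is open, and it increases with
$X$. The Dirichlet series in \eqref{eq:theta} has first coefficient $1$, so
by uniqueness for the Fourier transform, no $\Theta_h$ vanishes identically.
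Thus these open sets cover the space, and the claim follows.

Now let $\chi$ be exceptional, with conductor $c\in(R,2R]$. By
\eqref{eq:stable}, the function $\Phi(s)=\gamma(s)^{1/k}G_\chi(s)$
continues to an entire $k$th root of $\Lambda(s,\pi\otimes\chi)$. It decays
exponentially in vertical strips. Taking $k$th roots in the functional
equation, we get
$$
\Phi(s)=\omega c^{1-2s}\overline{\Phi(1-\bar{s})}
$$
for a constant $\omega$ of modulus $1$. We move the contour in
\eqref{eq:theta} to the critical line and find that
$$
\Theta_\chi(x)=\frac1{2\pi}\int_\R\Phi(\tfrac12+it)x^{-it}\,dt
=\omega\,\overline{\Theta_\chi\Bigl(\frac1{c^2x}\Bigr)}.
$$
Combining this with \eqref{eq:lower} and summing over $\chi$, we have
\begin{equation}\label{eq:count}
\frac{\NN(R)}X\le\int_{1/(4XR^2)}^{X/R^2}\;
\sum_{c\le2R}\;\sum_{\substack{\chi\bmod c\\\text{primitive}}}
|\Theta_\chi(x)|^2\,\frac{dx}x,
\end{equation}
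where $\NN(R)$ now counts only the characters of our chosen parity.

For $R\ge1$, any interval $I$ of length $R^2$ and any complex numbers
$u_n$, the large sieve \cite[Theorem~7.13]{ik} gives
$$
\sum_{c\le2R}\;\sum_{\substack{\chi\bmod c\\\text{primitive}}}
\Bigl|\sum_{n\in I}u_n\chi(n)\Bigr|^2\ll R^2\sum_{n\in I}|u_n|^2.
$$
We split the series for $\Theta_\chi(x)$ into the ranges
$(j-1)R^2<n\le jR^2$, and use the inequality
$\bigl|\sum_jz_j\bigr|^2\le\zeta(2)\sum_jj^2|z_j|^2$. For $x\asymp R^{-2}$,
this shows that the double sum in \eqref{eq:count} is
$$
\ll R^2\sum_{n=1}^\infty\frac{|b(n)|^2}n
\Bigl(1+\frac{n}{R^2}\Bigr)^2|V(nx)|^2
\ll R^2\sum_{n=1}^\infty\frac{|b(n)|^2}nW\Bigl(\frac{n}{R^2}\Bigr),
$$
where $W(t)=\min(t^{2\theta},t^{-2})$. The range of integration in
\eqref{eq:count} has bounded logarithmic length, so $\NN(R)$ obeys the
same bound. Therefore, for $0<\varepsilon\le1$,
$$
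\int_1^\infty\frac{\NN(R)}{R^{3+2\varepsilon}}\,dR
\ll\sum_{n=1}^\infty\frac{|b(n)|^2}{n^{1+\varepsilon}}
\int_0^\infty W(t)t^\varepsilon\,\frac{dt}t
\ll\varepsilon^{-r/k^2},
$$
by Lemma~\ref{lem:meansquare}.

\section{Proof of Theorem~\ref{thm:main}}
Let $\pi=\pi_1\boxplus\cdots\boxplus\pi_r$, and suppose for a contradiction
that all but finitely many zeros of $\Lambda(s,\pi)$ have order divisible
by $k$. Twisting $\pi$ by $|\det|^{it}$ with $t\in\R$ translates the zeros,
preserves $N$, and adds $2kit$ to $\sum_j\mu_j$. We may thus assume that
$\sum_j\mu_j\in\R$, so that Proposition~\ref{prop:recip} applies. By
hypothesis, $D=q^2$ is a positive integer, so $q$ is either an integer or
irrational.

\subsection{Integral $q$}\label{sec:integral}
If $q\in\Z$ then $q$ divides $N$, and hence $M$. Let $c=Mm$, where $m$ is
any positive integer coprime to $M$. For $\alpha=1/c$, the point
$-1/(q\alpha)=-c/q$ is an integer, so Proposition~\ref{prop:recip} gives
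$$
G(s,1/c)\equiv C\lambda^s\tG(s,1),\quad\text{with}\quad\lambda=\frac{q}{c^2}.
$$
If $(n,c)=1$ and $\lambda n\in\Z$ then $c^2\mid q$, which is impossible
because $q\le c$ and $c>1$. By Proposition~\ref{prop:exist}, there are at
least $\varphi^*(m)$ exceptional characters of conductor $Mm$.

The series $\sum_{(m,M)=1}\varphi^*(m)m^{-s}$ equals
$\zeta(s-1)/\zeta(s)^2$ with the Euler factors at $p\mid M$ removed. Hence
the sum of its coefficients up to $x$ is asymptotic to a positive constant
times $x^2$. It follows that, for all sufficiently large $R$,
$$
\NN(R)\ge\sum_{\substack{R/M<m\le2R/M\\(m,M)=1}}\varphi^*(m)\gg R^2.
$$
The integral in Proposition~\ref{prop:scarce} is therefore
$\gg\varepsilon^{-1}$ as $\varepsilon\to0^+$. Since $r<k^2$, this is a
contradiction. Thus the theorem holds whenever $N$ is the $k$th power of an
integer.

\subsection{Irrational $q$}
Suppose now that $D$ is not a square. Then neither is $DM^2$, so by the
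solubility of Pell's equation there are positive integers $u$ and $v$ with
$$
u^2-Dv^2=1\quad\text{and}\quad M\mid v.
$$
Consider the non-zero real numbers
$$
\alpha_1=\frac1{Dv},\qquad\alpha_2=u-qv,\qquad\alpha_3=-\frac{u}q.
$$
Since $(u-qv)(u+qv)=1$, we have
$$
-\frac1{q\alpha_1}=-qv=\alpha_2-u,\qquad
-\frac1{q\alpha_2}=-\frac{u+qv}q=\alpha_3-v,\qquad
-\frac1{q\alpha_3}=\frac1u.
$$
By Proposition~\ref{prop:recip} and periodicity, there are constants
$C_1,C_2,C_3$ such that
\begin{align*}
G(s,\alpha_1)&\equiv C_1(q\alpha_1^2)^s\,\tG(s,\alpha_2),\\
\tG(s,\alpha_2)&\equiv C_2(q\alpha_2^2)^s\,G(s,\alpha_3),\\
G(s,\alpha_3)&\equiv C_3(q\alpha_3^2)^s\,\tG(s,1/u).
\end{align*}
The relation $\equiv$ is preserved under multiplication by entire
functions. Hence, with $c=Dv$,
$$
G(s,1/c)\equiv C_1C_2C_3\,\lambda^s\tG(s,1/u),
$$
where
$$
\lambda=q^3(\alpha_1\alpha_2\alpha_3)^2
=\frac{u^2}{D^2v^2}\Bigl((u^2+Dv^2)q-2Duv\Bigr).
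$$
This number is positive and irrational, so $\lambda n\notin\Z$ for every
$n\ge1$. As $M\mid c$, Proposition~\ref{prop:exist} applies. Since $M$ is
even, $c_2$ is odd, and so $\varphi^*(c_2)\ge1$. Thus there is an
exceptional character $\chi$ of conductor $c$.

Finally, consider $\pi\otimes\chi$. It is again an isobaric sum of $r$
pairwise non-isomorphic unitary cuspidal representations, and by
\eqref{eq:stable} its conductor is $(c^2)^k$. By \S\ref{sec:integral},
$\Lambda(s,\pi\otimes\chi)$ has infinitely many zeros whose order is not
divisible by $k$. This contradicts the fact that $\chi$ is exceptional, and
the theorem is proved.

\begin{thebibliography}{99}
\bibitem{ac}
J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the
advanced theory of the trace formula}, Ann. of Math. Stud., vol.~120,
Princeton University Press, 1989.

\bibitem{b03}
A.~R. Booker, \emph{Poles of Artin $L$-functions and the strong Artin
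conjecture}, Ann. of Math. (2) \textbf{158} (2003), 1089--1098.

\bibitem{b15}
A.~R. Booker, \emph{$L$-functions as distributions}, Math. Ann.
\textbf{363} (2015), 423--454.

\bibitem{b16}
A.~R. Booker, \emph{Simple zeros of degree $2$ $L$-functions}, J. Eur.
Math. Soc. \textbf{18} (2016), 813--823.

\bibitem{blz}
A.~R. Booker, M.~Lee, and N.~Zubrilina, \emph{Towards a twistless converse
theorem}, arXiv:2611.07921.

\bibitem{cg}
J.~B. Conrey and A.~Ghosh, \emph{Simple zeros of the Ramanujan
$\tau$-Dirichlet series}, Invent. Math. \textbf{94} (1988), 403--419.

\bibitem{di}
W.~Duke and H.~Iwaniec, \emph{Estimates for coefficients of
$L$-functions.~I}, Automorphic forms and analytic number theory
(Montreal, 1989), Univ. Montr\'eal, 1990, pp.~43--47.

\bibitem{duren}
P.~L. Duren, \emph{Univalent functions}, Grundlehren Math. Wiss.,
vol.~259, Springer, 1983.

\bibitem{gj}
R.~Godement and H.~Jacquet, \emph{Zeta functions of simple algebras},
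Lecture Notes in Math., vol.~260, Springer, 1972.

\bibitem{hafner}
J.~L. Hafner, \emph{Zeros on the critical line for Dirichlet series attached
to certain cusp forms}, Math. Ann. \textbf{264} (1983), 21--37.

\bibitem{hardy}
G.~H. Hardy, \emph{Sur les z\'eros de la fonction $\zeta(s)$ de Riemann},
C. R. Acad. Sci. Paris \textbf{158} (1914), 1012--1014.

\bibitem{ik}
H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc.
Colloq. Publ., vol.~53, American Mathematical Society, 2004.

\bibitem{js81}
H.~Jacquet and J.~A. Shalika, \emph{On Euler products and the classification
of automorphic representations. I, II}, Amer. J. Math. \textbf{103} (1981),
499--558, 777--815.

\bibitem{js85}
H.~Jacquet and J.~A. Shalika, \emph{A lemma on highly ramified
$\epsilon$-factors}, Math. Ann. \textbf{271} (1985), 319--332.

\bibitem{kp53}
J.~Kaczorowski and A.~Perelli, \emph{On the structure of the Selberg
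class, V: $1<d<5/3$}, Invent. Math. \textbf{150} (2002), 485--516.

\bibitem{kp2}
J.~Kaczorowski and A.~Perelli, \emph{On the structure of the Selberg
class, VII: $1<d<2$}, Ann. of Math. (2) \textbf{173} (2011), 1397--1441.

\bibitem{kp15}
J.~Kaczorowski and A.~Perelli, \emph{Twists, Euler products and a converse
theorem for $L$-functions of degree $2$}, Ann. Sc. Norm. Super. Pisa Cl.
Sci. (5) \textbf{14} (2015), 441--480.

\bibitem{kpr}
J.~Kaczorowski, A.~Perelli, and M.~Radziejewski, \emph{Forbidden conductors
of $L$-functions and continued fractions of particular form}, Acta Arith.
\textbf{210} (2023), 1--21.

\bibitem{ks}
H.~H. Kim and F.~Shahidi, \emph{Functorial products for $\GL_2\times\GL_3$
and the symmetric cube for $\GL_2$}, Ann. of Math. (2) \textbf{155} (2002),
837--893.

\bibitem{oliver}
T.~Oliver, \emph{Notes on low degree $L$-data}, arXiv:1601.05009.

\bibitem{ram}
D.~Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and
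multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. (2) \textbf{152}
(2000), 45--111.

\bibitem{rs}
Z.~Rudnick and P.~Sarnak, \emph{Zeros of principal $L$-functions and random
matrix theory}, Duke Math. J. \textbf{81} (1996), 269--322.
\end{thebibliography}
\end{document}
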